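\documentclass[reqno]{amsart}
\usepackage[top=1.1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\jp}[1]{\langle #1\rangle}

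\begin{document}

\title[Continuous semiflows for the 3D Navier-Stokes equations]{Continuous semiflows of weak solutions to the 3D deterministic and stochastic Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3D incompressible Navier-Stokes equations on the torus generate a continuous dynamical system on the whole energy space. A global weak solution can be assigned to every $L^2$ datum so that the semigroup law holds at all times and the solution depends continuously, in the $L^2$ norm, on time and on the datum. The semiflow is compact, has a global attractor, and agrees with the classical solution as long as the latter stays below an arbitrary prescribed size. For every additive trace class noise we obtain a continuous random dynamical system of probabilistically strong solutions, with a Feller transition semigroup on $L^2$ and a compact random attractor.

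The proof applies convex integration to the vector field of the equation instead of a single trajectory. The oscillations are functions of the current state, and they are created by feedback.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection{Deterministic Navier-Stokes equations}

This paper concerns the Cauchy problem for the Navier-Stokes equations (NSE) on $\T^3=\R^3/\Z^3$,
\begin{equation}\label{NSE}
\left\{\aligned
&\partial_t v-\Delta v+\div(v\otimes v)+\nabla p=f,\\
&\div v=0,\\
&v(0)=v_0 .
\endaligned\right.
\end{equation}
The viscosity has been scaled to one. The datum $v_0$ and the time-independent force $f$ belong to the space $H$ of divergence-free, mean-free vector fields in $L^2(\T^3)$, whose norm is denoted by $\|\cdot\|$.

In two dimensions the NSE define a continuous semigroup on $H$, and the theory of attractors and invariant measures is built on this fact. In three dimensions Leray \cite{Leray} and Hopf \cite{Hopf} constructed a global weak solution for each datum. Weak solutions need not be unique \cite{BV19}, so a dynamical system can only be obtained by selecting one solution for each datum. One would like the selection to have three properties:
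\begin{enumerate}[(a)]
\item each trajectory is continuous in $H$;
\item the semigroup law holds;
\item the solution depends continuously on the datum.
\end{enumerate}
Property (a) was achieved for all data by Cheskidov, Zeng and Zhang \cite{CZZ24}. Versions of (b) follow from abstract selection theorems \cite{CK20,HZZ23}, which give only measurable dependence on the datum. Regarding (c), Hofmanov\'a, Zhu and Zhu point out in the introduction of \cite{HZZ23} that no continuous selection had been obtained, and we know of none since.

Our first result gives the three properties at once. Weak solutions are understood in the sense of distributions, see \eqref{weak} below, and $A_0$ denotes a large absolute constant.

\begin{theorem}[Continuous semiflow on the energy space]\label{thm-semiflow}
Let $f\in H$ and $A\geq A_0$. There exist maps $S_t:H\to H$, $t\geq0$, with the following properties.
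\begin{enumerate}[(i)]
\item Solutions: for every $v_0\in H$, the function $v(t)=S_tv_0$ is a global weak solution of \eqref{NSE}.
\item Semigroup law: $S_0=\Id$ and $S_{t+s}=S_tS_s$ for all $t,s\geq 0$.
\item Continuity: the map $(t,v_0)\mapsto S_tv_0$ is continuous from $[0,\infty)\times H$ to $H$. For $t>0$, the map $S_t$ sends weakly convergent sequences to strongly convergent ones.
\item Global attractor: there is a compact set $\mathcal A\subset H$ with $S_t\mathcal A=\mathcal A$ for all $t\geq0$, which attracts every bounded set in the norm of $H$.
\item Consistency: if $\wt v$ is a weak solution on $[0,t_1]$ with datum $v_0$ and $\sup_{[0,t_1]}\|\wt v\|_{H^{3/4}}\leq A$, then $S_tv_0=\wt v(t)$ on $[0,t_1]$.
\end{enumerate}
For each $f$ and $A$ there are infinitely many such semiflows.
\end{theorem}

The space $H^{3/4}$ is subcritical, so (v) says that $S_t$ extends the classical local flow, up to a size $A$ that we may prescribe. The next result shows that for large $A$ the semiflow leaves the classical theory only on a small set of times.

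\begin{theorem}[Relation to classical and Leray-Hopf solutions]\label{thm-leray}
Let $f=0$. The semiflows $S^A_t$, $A\geq A_0$, of Theorem \ref{thm-semiflow} can be chosen so that the following holds.
\begin{enumerate}[(i)]
\item If $\|v_0\|\leq A$, then $S^A_tv_0$ is smooth outside a closed set of times contained in $[0,A]$, of measure at most $(1+4\|v_0\|^2)A^{-2}$.
\item Every trajectory is eventually smooth and decays exponentially, uniformly for bounded sets of data. In particular $\mathcal A=\{0\}$.
\item For every $v_0\in H$ and every sequence $A_n\to\infty$, a subsequence of $S^{A_n}_tv_0$ converges in $L^2_{\rm loc}([0,\infty);H)$ to a Leray-Hopf solution with datum $v_0$.
\end{enumerate}
\end{theorem}

\subsection{Stochastic Navier-Stokes equations}

We next consider
\begin{equation}\label{SNSE}
\mathrm{d}v+\big(-\Delta v+\div(v\otimes v)+\nabla p\big)\d t=\mathrm{d}W,\qquad \div v=0,\qquad v(0)=v_0 .
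\end{equation}
The construction is pathwise, so at first $W$ is a deterministic path. Set
\[
[W]_T:=\sup_{0\leq s<t\leq T}\frac{\|W(t)-W(s)\|}{(t-s)^{2/5}},\qquad (\theta_sW)(t):=W(s+t)-W(s).
\]
Let $\cW$ be the space of paths $W:[0,\infty)\to H$ with $W(0)=0$ and $[W]_T<\infty$ for all $T$, with the topology given by these seminorms. It contains $W(t)=tf$ and almost every path of a trace class Wiener process. A \emph{weak solution} of \eqref{SNSE} is a continuous $H$-valued function $v$ such that
\begin{equation}\label{weak}
(v(t),\phi)=(v_0,\phi)+\int_0^t\!\!\int_{\T^3}\big(v\cdot\Delta\phi+v\otimes v:\nabla\phi\big)\d x\d s+(W(t),\phi)
\end{equation}
for all $t$ and all smooth $\phi\in H$. The choice $W(t)=tf$ gives \eqref{NSE}.

\begin{theorem}[Continuous solution operator]\label{thm-cocycle}
Let $A\geq A_0$ and $T:=A$. There exists a continuous map $\varphi:[0,\infty)\times\cW\times H\to H$ with the following properties.
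\begin{enumerate}[(i)]
\item The function $t\mapsto\varphi(t,W,v_0)$ is a weak solution of \eqref{SNSE}. Its value at time $t$ depends on $W$ only through $W|_{[0,t]}$.
\item For all $t,s\geq0$, $W\in\cW$ and $v_0\in H$,
\[
\varphi(t+s,W,v_0)=\varphi\big(t,\theta_sW,\varphi(s,W,v_0)\big).
\]
\item For $t>0$, the map $\varphi(t,W,\cdot)$ sends weakly convergent sequences to strongly convergent ones. The image of $\{[W]_t+\|v_0\|\leq R\}$ under $\varphi(t,\cdot,\cdot)$ is relatively compact for every $R$.
\item There is a constant $C$, independent of $W$ and $v_0$, such that
\[
\sup_{t\leq T}\|\varphi(t,W,v_0)\|\leq C(1+\|v_0\|+[W]_T),\qquad
\|\varphi(T,W,v_0)\|\leq\tfrac12\|v_0\|+C(1+[W]_T).
\]
\item Every weak solution on $[0,t_1]$ whose $H^{3/4}$ norm stays below $A$ coincides there with $\varphi(\cdot,W,v_0)$.
\end{enumerate}
\end{theorem}

Now let $W$ be a $GG^*$-Wiener process in $H$ on a stochastic basis with normal filtration $\{\mathcal F_t\}$. The operator $G$ is Hilbert-Schmidt, and no non-degeneracy is assumed. Put $W_f(t):=tf+W(t)$.

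\begin{corollary}[Feller Markov solutions and random dynamical system]\label{cor-stoch}
For every $\mathcal F_0$-measurable $v_0$, the process $\varphi(t,W_f,v_0)$ is a probabilistically strong solution of \eqref{SNSE} driven by $W_f$, with paths in $C([0,\infty);H)$. Moreover:
\begin{enumerate}[(i)]
\item these solutions form a strong Markov process on $H$, whose transition semigroup is Feller for the norm of $H$ and has an invariant probability measure;
\item over the two-sided Wiener shift, $\varphi$ defines a continuous random dynamical system on $H$ which has a compact random attractor;
\item there are infinitely many maps $\varphi$ as in Theorem \ref{thm-cocycle} with pairwise different transition semigroups.
\end{enumerate}
\end{corollary}

\subsection{Comparison with previous works}

\paragraph{\it Deterministic NSE}
Convex integration was brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DLS09}, and to the NSE by Buckmaster and Vicol \cite{BV19}. Solutions with prescribed $L^2$ data were obtained in \cite{BCV22,BMS21}. The energy jump at the initial time was removed in \cite{CZZ24}, and solutions with decreasing energy were constructed in \cite{CZZ25} for $H^{1/2}$ data. These schemes treat one datum at a time. Their perturbations are prescribed functions of time, so a solution restarted at a later time need not follow its original course.

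The long-time theory of the 3D NSE has had to do without a continuous semigroup on $H$. It uses weak attractors \cite{FT87,CF06}, trajectory spaces \cite{Sell96}, or generalized semiflows under an unproved continuity hypothesis \cite{Ball97}. Cardona and Kapitanski \cite{CK20} adapted Krylov's selection method to obtain measurable semiflows, and non-uniqueness of such selections was proved in \cite{HZZ23}.

\medskip
\paragraph{\it Stochastic NSE}
We refer to \cite{F08} for the classical theory and its open problems. Da Prato and Debussche \cite{DD03} and Flandoli and Romito \cite{FR08} constructed Markov families of martingale solutions. For sufficiently non-degenerate noise they proved the strong Feller property on spaces of regular data. Probabilistically strong solutions for all $L^2$ data were constructed in \cite{HZZ23}, and with continuous paths in \cite{CZZ24}. A measurable random dynamical system for rough transport noise, with the energy as an additional state variable, was selected in \cite{CHNR22}. To our knowledge, neither a Feller selection on $H$ for general additive noise nor a continuous random dynamical system on $H$ was known.

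The table lists the properties established for general $L^2$ data.
\[
\begin{array}{llll}
\hline
\text{Results} & \text{Trajectories} & \text{Semigroup law} & \text{Dependence on the datum}\\
\hline
\text{\cite{Leray,Hopf}} & C_{\rm weak}([0,\infty);L^2) & \text{--} & \text{--}\\
\text{\cite{CK20,HZZ23}} & C_{\rm weak}([0,\infty);L^2) & \text{by abstract selection} & \text{measurable}\\
\text{\cite{CZZ24}} & C([0,\infty);L^2) & \text{--} & \text{--}\\
\text{Theorem \ref{thm-semiflow}} & C([0,\infty);L^2) & \text{at all times and states} & \text{continuous in }L^2\\
\hline
\end{array}
\]

\medskip
\paragraph{\it Current work}
We iterate on autonomous evolution equations, each of which is globally well posed on $H$. The semigroup law then holds at every stage and survives in the limit. The difficulty is to make the flows converge, with control near $t=0$, for all data at once.

Three ingredients come from earlier work. From \cite{CZZ24} we take the idea that the Reynolds stress should be made small near the initial time by a frequency truncation, and then corrected on intervals that grow backward to $t=0$. In our scheme both features have to be produced by the state, since no clock is available. Our building blocks are the logarithmic Mikado flows of Zhao \cite{Zhao26}, which refine the stationary flows of \cite{DS17,Luo19}. Finally, driving fast variables to a function of slow ones is the standard backstepping idea of control theory \cite{KKK95}.

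\subsection{Further comments and remarks}\label{subsec-remarks}

$(i)$ {\it The threshold $A$.} Suppose that two different weak solutions $v^1,v^2$ share a datum and are smooth for $t>0$. Then no continuous semiflow satisfies Theorem \ref{thm-semiflow}(v) for all $A$. Indeed, we would have $v^j(t+s)=S_tv^j(s)$ for $s>0$, and letting $s\to0$ would give $v^1=v^2$. By weak-strong uniqueness, the same argument rules out a continuous semiflow of Leray-Hopf solutions. On $\R^3$, such pairs were predicted in \cite{JS15} and obtained with computer assistance in \cite{HWY25}. We therefore expect that a finite threshold is necessary on $\T^3$ as well. This is not used below.

\medskip
$(ii)$ {\it What is not proved.} As in \cite{CZZ24,HZZ23}, our solutions are not claimed to lie in $L^2_tH^1_x$ or to satisfy the energy inequality. Their energy may increase while they are outside the classical regime. We do not know whether a continuous semiflow with non-increasing energy exists.

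\medskip
$(iii)$ {\it Approximation of the noise.} Piecewise linear interpolations of a Wiener path converge in $\cW$ almost surely. By Theorem \ref{thm-cocycle}, the corresponding deterministic solutions converge almost surely to the stochastic one.

\bigskip
{\bf Notations.} We write $(\cdot,\cdot)$ for the $L^2$ pairing and $\jp{u}:=(1+\|u\|^2)^{1/2}$. With $\Lambda=(-\Delta)^{1/2}$, the space $H^s$ consists of the divergence-free, mean-free fields with $\|u\|_{H^s}:=\|\Lambda^su\|<\infty$. Since $\Lambda\geq2\pi$ on $H$, these norms increase with $s$. We denote by $P_N$ the spectral projection onto $\{\Lambda\leq N\}$, and $Q_N:=\Id-P_N$. The Leray projection $\P$ and the operator $\Delta^{-1}$ are defined to annihilate constants. Matrices carry the Frobenius norm. We use the Lipschitz cutoff
\[
\kappa(s):=\min\{1,(s-1)_+\},
\]
which vanishes for $s\leq1$ and equals one for $s\geq2$.

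\section{Strategy of proof}\label{sec-strategy}

From now on we fix $A\geq A_0$ and set
\[
T:=A,\qquad K:=\{u\in H:\|u\|_{H^{3/4}}\leq A\}.
\]
The set $K$ is closed and convex in $H$, and $P_NK\subset K$ for every $N$. The size of the data is measured by
\begin{equation}\label{def-m}
m:=1+\|v_0\|+[W]_T .
\end{equation}

\subsection{Relaxed Navier-Stokes-Reynolds systems}

Let $B(u):=-\P\div(u\otimes u)$. We measure a force by the smallest stress that produces it:
\[
\|F\|_Y:=\inf\{\|R\|_{L^1}:\ R=R^{\top},\ F=\P\div R\}.
\]
The norm $\|F\|_Z$ is defined in the same way with $L^{4/3}$ in place of $L^1$. For a vector field $g$, the symmetric matrix $R=\nabla\Delta^{-1}g+(\nabla\Delta^{-1}g)^\top$ satisfies $\P\div R=\P g$, and the kernel of $\nabla\Delta^{-1}$ is integrable. Together with the embeddings $H^{3/4}\subset L^4$ and $H^2\subset L^\infty$, this gives
\begin{gather}
\|F\|_Y\leq\|F\|_Z\leq2\|F\|_{H^{-1}},\qquad \|F\|_{H^{-7/4}}\leq C\|F\|_Z,\qquad \|F\|_{H^{-3}}\leq C\|F\|_Y,\label{embed}\\
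\|\P g\|_Y\leq C\|g\|_{L^1},\qquad \|B(u)-B(u')\|_Y\leq(\|u\|+\|u'\|)\|u-u'\|.\label{B-lip}
\end{gather}

\begin{definition}\label{def-drift}
A map $X:H\to H^{-1}$ is a \emph{drift} if the following conditions hold.
\begin{enumerate}[\rm (D1)]
\item There is $L$ such that $\|X(u)\|_{H^{-1}}\leq L\jp u$ and $\|X(u)-X(u')\|_Z\leq L\|u-u'\|$ for all $u,u'\in H$.
\item $X(u)=B(u)$ for all $u\in K$.
\item The defect $r_X(u):=\|X(u)-B(u)\|_Y$ satisfies $r_X(u)\leq1+3\|u\|^2$ for all $u\in H$.
\end{enumerate}
\end{definition}

To a drift we associate the equation
\begin{equation}\label{relaxed}
\mathrm{d}U=\big(\Delta U+X(U)\big)\d t+\mathrm{d}W,\qquad U(0)=v_0,
\end{equation}
understood as in \eqref{weak}. This is a Navier-Stokes-Reynolds system in which the stress is a function of the current state, of size $r_X(U)$ in $L^1$. We show in Section \ref{sec-wp} that \eqref{relaxed} has a unique global solution in $C([0,\infty);H)$.

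\subsection{Truncated Navier-Stokes equations}

Let $\Pi:H\to K$ be the nearest point projection. For a small $\varrho>0$, the initial drift is
\begin{equation}\label{def-X0}
X_{\rm tr}(u):=\Big(1-\kappa\big(\|u-\Pi u\|/\varrho\big)\Big)B(\Pi u).
\end{equation}
It is a version of the globally modified NSE of \cite{CRK06} that is Lipschitz continuous on $H$.

\begin{lemma}\label{lem-X0}
If $\varrho$ is small enough in terms of $A$, then $X_{\rm tr}$ is a drift, it is bounded in $H^{-1}$, and
\begin{equation}\label{X0-est}
r_{X_{\rm tr}}(u)\leq2\|u\|^2\quad(u\in H),\qquad |(X_{\rm tr}(u),u)|\leq A^{-1}\|u\|_{H^1}^2\quad(u\in H^1).
\end{equation}
\end{lemma}

\subsection{Feedback convex integration scheme}

Let $X$ be a drift. For each low frequency state $\bar u=P_Mu$ we construct an oscillation $w(u)$, at frequencies far above $M$, such that
\[
B(\bar u+w)\approx X(\bar u),\qquad \Delta w\approx0\qquad\text{in }Y.
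\]
The first candidate for the new drift is $X(u-w(u))-\Delta w(u)$. Along its flow, the variable $y=u-w(u)$ solves the old equation up to a small error. Viscosity removes the high modes of $y$ in a very short time. After that time the state has the form $\bar u+w$, where the new defect is small. Thus the term $-\Delta w$, which is negligible as a stress, creates and sustains the oscillation.

This candidate does not reduce the defect at states that do not yet contain the oscillation. Every later step would then add an oscillation of the same size, and the limit would be discontinuous at $t=0$. We therefore add a switch. While the high modes of $y$ are not small, the drift is replaced by a Galerkin truncation of the true nonlinearity. The switch acts for too short a time to change the trajectory, but it makes the defects tend to zero uniformly on compact subsets of $H$.

\begin{proposition}[Main iteration]\label{prop-main}
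Let $X$ be a drift, $\delta\in(0,1)$ and $\tau\in(0,T)$. There exist a drift $\wt X$ and $M\geq1$ with the following properties, where $r:=r_X$ and $\wt r:=r_{\wt X}$. First,
\begin{equation}\label{it-static}
\wt r(u)\leq\delta+2\|u\|\,\|Q_{1/\delta}u\|\qquad\text{whenever }\|u\|\leq1/\delta .
\end{equation}
Second, let $U$ and $\wt U$ solve \eqref{relaxed} with drifts $X$ and $\wt X$ and with the same arbitrary data $(W,v_0)$. For $t\in[0,T]$,
\begin{align}
\|\wt U(t)-U(t)\|&\leq5\,r(P_MU(t))^{1/2}+5\,r(P_Mv_0)^{1/2}+\delta m,\label{it-early}\\
\|\wt U(t)-U(t)\|_{H^{-1}}&\leq\delta m.\label{it-weak}
\end{align}
For $t\in[\tau,T]$,
\begin{align}
\|\wt U(t)-U(t)\|&\leq5\,r(U(t))^{1/2}+\delta m,\label{it-late}\\
\wt r(\wt U(t))&\leq\delta m^2,\label{it-stress}\\
\|\wt U(t)-U(t)\|_{H^{3/4}}&\leq\delta m\qquad\text{if }\ \|U(t)\|_{H^{3/4}}+\delta m\leq A.\label{it-reg}
\end{align}
\end{proposition}

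Proposition \ref{prop-main} is proved in Sections \ref{sec-flow} and \ref{sec-stress}. The main results are deduced from it in Section \ref{sec-proofs}.

\section{Well-posedness of the relaxed systems}\label{sec-wp}

For a path $g$ with $[g]_T<\infty$ and for $F\in L^\infty(0,T;H^{-1})$, define
\[
\cI g(t):=e^{t\Delta}(g(t)-g(0))-\int_0^t\Delta e^{(t-s)\Delta}(g(t)-g(s))\d s,\qquad
\cJ F(t):=\int_0^te^{(t-s)\Delta}F(s)\d s .
\]
Thus $\cI g$ is the convolution $\int_0^te^{(t-s)\Delta}\d g(s)$. If $g$ takes values in a finite-dimensional space of trigonometric polynomials, then
\begin{equation}\label{parts}
g(t)=e^{t\Delta}g(0)+\cI g(t)-\cJ(\Delta g)(t).
\end{equation}
We use the smoothing estimate $\|e^{t\Delta}u\|_{H^{s+a}}\leq Ct^{-a/2}\|u\|_{H^s}$ for $a\geq0$. Since $7/18<2/5$, it gives, for $t\leq T$,
\begin{equation}\label{I-est}
\|\cI g(t)\|_{H^{7/9}}\leq C[g]_T,\qquad\text{and}\qquad \|\cI g(t)\|_{H^{3/4}}\leq CN^{-1/36}[g]_T\quad\text{if }P_Ng\equiv0 .
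\end{equation}
It also gives
\begin{equation}\label{J-est}
\|\cJ F(t)\|\leq C\int_0^t\frac{\|F(s)\|_{H^{-1}}}{(t-s)^{1/2}}\d s,\qquad
\|\cJ F(t)\|\leq C\int_0^t\frac{\|F(s)\|_Z}{(t-s)^{7/8}}\d s,
\end{equation}
and $\|\cJ F(t)\|_{H^{7/9}}\leq C\|F\|_{L^\infty(0,T;H^{-1})}$. Here $C$ depends only on $T$. Both $\cI g$ and $\cJ F$ are bounded in $H^{7/9}$ and have continuous Fourier coefficients, so they are continuous in $H^{3/4}$.

Solving for each Fourier mode shows that \eqref{relaxed} is equivalent to
\begin{equation}\label{mild}
U=\xi+\cJ X(U),
\end{equation}
where $\xi(t)=e^{t\Delta}v_0+\cI W(t)$.

\begin{lemma}\label{lem-wp}
Let $X$ be a drift. For every $\xi\in C([0,T];H)$, equation \eqref{mild} has a unique solution $U\in C([0,T];H)$, and
\begin{equation}\label{apriori}
\sup_{[0,T]}\|U\|\leq C\big(1+\sup_{[0,T]}\|\xi\|\big).
\end{equation}
If $U'$ is the solution corresponding to $\xi'$, then
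\begin{equation}\label{stability}
\|\cJ X(U)(t)-\cJ X(U')(t)\|\leq C\int_0^t(t-s)^{-7/8}\|\xi(s)-\xi'(s)\|\d s .
\end{equation}
The constant $C$ depends only on $L$ and $T$.
\end{lemma}

\begin{proof}
By (D1) and \eqref{J-est}, the map $U\mapsto\xi+\cJ X(U)$ is a contraction on $C([0,T];H)$ for the norm $\sup_te^{-\lambda t}\|U(t)\|$, if $\lambda$ is large in terms of $L$. This gives existence, uniqueness and \eqref{apriori}.

The function $g=\|U-U'\|$ satisfies the hypothesis of Lemma \ref{lem-gronwall} with $d=\|\xi-\xi'\|$. Insert the resulting bound for $g$ in the second inequality of \eqref{J-est}. The convolution of $t^{-7/8}$ with itself is at most $Ct^{-7/8}$ on $[0,T]$, so \eqref{stability} follows.
\end{proof}

The lemma holds on every finite interval, so \eqref{relaxed} has a unique global solution. By uniqueness, its solution operator is causal and satisfies the cocycle identity of Theorem \ref{thm-cocycle}(ii). For $t\leq T$ we also have, with $C$ depending on $L$ and $T$,
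\begin{equation}\label{U-est}
\|U(t)\|+\|U(t)-e^{t\Delta}v_0\|_{H^{7/9}}\leq Cm,\qquad \|U(t)-\xi(t)\|\leq Ct^{1/2}m .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem-X0}]
The projection $\Pi$ is $1$-Lipschitz, $\|\Pi u\|\leq\|u\|$, and $\|\Pi u\|_{L^4}\leq CA$. Hence $\|B(\Pi u)\|_{H^{-1}}\leq CA^2$, and H\"older's inequality gives
\[
\|B(\Pi u)-B(\Pi u')\|_Z\leq CA\|u-u'\|.
\]
The cutoff in \eqref{def-X0} is bounded and Lipschitz, so (D1) holds. Condition (D2) is clear. The first bound in \eqref{X0-est}, and thus (D3), follows from $\|B(u)\|_Y\leq\|u\|^2$.

Let $u\in H^1$. If $u\in K$, then $(X_{\rm tr}(u),u)=(B(u),u)=0$. We may therefore assume that $u\notin K$ and $\|u-\Pi u\|\leq2\varrho$. Choose $\mu>0$ such that $u_*:=(1+\mu\Lambda^{3/2})^{-1}u$ has $H^{3/4}$ norm equal to $A$. For $u'\in K$,
\[
(u-u_*,u'-u_*)=\mu(\Lambda^{3/4}u_*,\Lambda^{3/4}(u'-u_*))\leq0,
\]
so $u_*=\Pi u$. In particular $\|u_*\|_{H^1}$ and $\|u-u_*\|_{H^1}$ are at most $\|u\|_{H^1}$. Since $(B(u_*),u_*)=0$,
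\[
|(B(u_*),u)|\leq\|u_*\|_{L^4}\|u_*\|_{H^1}\|u-u_*\|_{L^4}\leq CA\varrho^{1/4}\|u\|_{H^1}^{7/4}.
\]
As $\|u\|_{H^1}\geq A\geq1$, it suffices to take $CA\varrho^{1/4}\leq A^{-1}$.
\end{proof}

\section{Intermittent velocity flow}\label{sec-flow}

\subsection{Logarithmic Mikado flows}

The next lemma is a periodic form of the perturbation step of Zhao \cite{Zhao26}. We include a proof. The blocks are independent of time, which is what allows us to keep the equations autonomous.

\begin{lemma}\label{lem-block}
Let $F\in Y$, $N\geq1$ and $\gamma>0$. There is a trigonometric polynomial $w\in H$ such that
\[
P_Nw=0,\qquad \|w\|^2\leq12\|F\|_Y,\qquad \|B(w)-F\|_Y+\|\Delta w\|_Y+\|w\|_{L^1}\leq\gamma .
\]
\end{lemma}

\begin{proof}
If $F=0$ we take $w=0$, so assume $F\neq0$.

\medskip
\noindent{\bf $\bullet$ The profile.} Fix $k\in\Z^3\setminus\{0\}$ and a unit vector $e\perp k$. Let $\Gamma:=\{n\in\Z^3:n\cdot k=0\}$, a lattice of rank two. For $s>0$, the function
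\[
p_s(x):=\sum_{n\in\Gamma}e^{-4\pi^2|n|^2s}e^{2\pi in\cdot x}
\]
is the average of the heat kernel along the direction $k$. Hence $p_s\geq0$ and $\|p_s\|_{L^1}=1$. The function $\phi^s:=\Delta^{-1}(e\cdot\nabla p_s)$ is bounded in $L^1$ uniformly in $s$, while
\[
\|\phi^s\|_{L^2}^2=\sum_{n\in\Gamma\setminus\{0\}}\frac{(e\cdot n)^2}{4\pi^2|n|^4}e^{-8\pi^2|n|^2s}\to\infty\qquad\text{as }s\to0 .
\]
Set $\phi:=\phi^s/\|\phi^s\|_{L^2}$ and $V:=p_se/\|\phi^s\|_{L^2}$. Both are invariant under translations along $k$, and
\begin{equation}\label{profile}
\|\phi\|_{L^2}=1,\qquad\Delta\phi=\div V,\qquad\|\phi\|_{L^1}+\|V\|_{L^1}\to0\quad\text{as }s\to0 .
\end{equation}

\medskip
\noindent{\bf $\bullet$ One direction.} For any vector field $J$ we have
\[
k\div J=\div(k\otimes J+J\otimes k)-(k\cdot\nabla)J.
\]
Thus, by \eqref{B-lip},
\begin{equation}\label{kdiv}
\|\P(k\div J)\|_Y\leq C_k\big(\|J\|_{L^1}+\|(k\cdot\nabla)J\|_{L^1}\big).
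\end{equation}
Let $a\in C^\infty(\T^3)$ and $\sigma\in\mathbb N$, and write $g_\sigma(x):=g(\sigma x)$. Define
\[
w^{(p)}:=a\,\phi_\sigma k,\qquad w^k:=\P w^{(p)} .
\]
The field $\Theta:=\nabla\Delta^{-1}(\phi^2-1)$ is invariant along $k$ and bounded in $L^1$ uniformly in $s$. For smooth $b$,
\[
b\,(\phi_\sigma^2-1)=\sigma^{-1}\big(\div(b\,\Theta_\sigma)-\nabla b\cdot\Theta_\sigma\big).
\]
We apply this identity with $b=a^2$ and with $b=k\cdot\nabla(a^2)$. Since
\[
\div\big(w^{(p)}\otimes w^{(p)}-a^2k\otimes k\big)=k\,(k\cdot\nabla(a^2))(\phi_\sigma^2-1),
\]
estimates \eqref{B-lip} and \eqref{kdiv} give, uniformly in $s$,
\begin{equation}\label{osc}
\big|\|w^{(p)}\|_{L^2}^2-|k|^2\|a\|_{L^2}^2\big|+\big\|\P\div(w^{(p)}\otimes w^{(p)}-a^2k\otimes k)\big\|_Y\leq C_{a,k}\,\sigma^{-1}.
\end{equation}

Now fix $\sigma$ and let $s\to0$. By \eqref{profile}, $w^{(p)}\to0$ in $L^1$ and $\phi_\sigma\rightharpoonup0$ in $L^2$. Since $\nabla\Delta^{-1}$ is compact on $L^2$,
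\[
w^k-w^{(p)}=-\int_{\T^3}w^{(p)}\d x-\nabla\Delta^{-1}\big((k\cdot\nabla a)\phi_\sigma\big)\to0\quad\text{in }L^2 .
\]
Next, $\Delta w^k=\P(k\Delta(a\phi_\sigma))$, and
\[
\Delta(a\phi_\sigma)=\div\big(\sigma aV_\sigma+2\phi_\sigma\nabla a\big)-\sigma\nabla a\cdot V_\sigma-\phi_\sigma\Delta a .
\]
In \eqref{kdiv} the derivative $k\cdot\nabla$ falls only on $a$ and $\nabla a$. Hence $\|\Delta w^k\|_Y\to0$ by \eqref{profile}.

Choosing first $\sigma$ and then $s$, we obtain for any $\gamma'>0$ a smooth $w^k\in H$ with
\begin{equation}\label{one-dir}
\|w^k\|^2\leq|k|^2\|a\|_{L^2}^2+\gamma',\qquad
\|B(w^k)+\P\div(a^2k\otimes k)\|_Y+\|\Delta w^k\|_Y+\|w^k\|_{L^1}\leq\gamma' .
\end{equation}

\medskip
\noindent{\bf $\bullet$ General stress.} Choose a smooth symmetric $R$ with $\|F+\P\div R\|_Y\leq\gamma'$ and $\|R\|_{L^1}\leq\|F\|_Y+\gamma'$. With $b:=(\gamma'^2+|R|^2)^{1/2}$ and the standard basis $e_1,e_2,e_3$,
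\[
R+3b\,\Id=\sum_i(b+R_{ii})\,e_i\otimes e_i+\sum_{i<j}\sum_\pm\frac{b\pm R_{ij}}2\,(e_i\pm e_j)\otimes(e_i\pm e_j).
\]
All coefficients are positive. The right-hand side thus has the form $\sum_ka_k^2\,k\otimes k$, with nine integer vectors $k$ and smooth $a_k$. Taking traces gives $\sum_k|k|^2a_k^2\leq11b$.

Choose the nine fields $w^k$ one after another as in \eqref{one-dir}, with $a=a_k$. We also require $\|w^k\|_{L^1}\|w^{k'}\|_{L^\infty}\leq\gamma'$ whenever $w^{k'}$ was chosen before $w^k$. Since $\P\div(b\,\Id)=0$, their sum $w'$ satisfies
\[
\|w'\|^2\leq11\|F\|_Y+C\gamma',\qquad\|B(w')-F\|_Y+\|\Delta w'\|_Y+\|w'\|_{L^1}\leq C\gamma',
\]
with an absolute constant $C$. Finally, $\|P_Nw'\|_{H^1}\leq C_N\|w'\|_{L^1}$, and $Q_{N'}w'\to0$ in $H^1$ as $N'\to\infty$. Hence $w:=P_{N'}Q_Nw'$ has the required properties, if $\gamma'$ is small and $N'$ is large.
\end{proof}

\subsection{Velocity perturbations as functions of the state}

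\begin{lemma}\label{lem-w}
Let $X$ be a drift, $\eta\in(0,1)$ and $M\geq1$, and write $\bar u:=P_Mu$. There is a constant $L'$ with the following property. For every $N\geq M$ there is a map $w:H\to H$, with values in a finite-dimensional space of trigonometric polynomials, such that for all $u,u'\in H$,
\begin{gather}
P_Nw(u)=0,\qquad\|w(u)-w(u')\|\leq L'\|\bar u-\bar u'\|,\label{w-lip}\\
\|w(u)\|\leq5\,r_X(\bar u)^{1/2}\leq9\jp{\bar u},\label{w-size}\\
\|\Delta w(u)\|_Y\leq\eta\jp{\bar u},\qquad\big\|X(\bar u)-\Delta w(u)-B(\bar u+w(u))\big\|_Y\leq4\eta\jp{\bar u}^2 .\label{w-stress}
\end{gather}
\end{lemma}

It is important that $L'$ does not depend on $N$.

\begin{proof}
Let $\mathbb B$ be the closed unit ball of the finite-dimensional space $P_MH$. The map $\bar u\mapsto\hat u:=\bar u/\jp{\bar u}$ is a homeomorphism from $P_MH$ onto the interior of $\mathbb B$. Define
\[
D(\hat u):=\jp{\bar u}^{-2}\big(X(\bar u)-B(\bar u)\big)=\jp{\bar u}^{-2}X(\bar u)-B(\hat u).
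\]
Since $X$ has linear growth, $D$ extends to a continuous map $\mathbb B\to Y$, equal to $-B$ on the boundary.

By compactness there are finitely many Lipschitz functions $\psi_i\geq0$ on $\mathbb B$ and points $z_i\in\mathbb B$ such that $\sum_i\psi_i^2=1$ and $\|D-D(z_i)\|_Y\leq\eta$ on $\operatorname{supp}\psi_i$. Put $F_i:=D(z_i)$ if $\|D(z_i)\|_Y>2\eta$, and $F_i:=0$ otherwise. Then
\begin{equation}\label{Fi}
\|D(z)-F_i\|_Y\leq3\eta,\qquad\|F_i\|_Y\leq2\|D(z)\|_Y\qquad\text{for }z\in\operatorname{supp}\psi_i .
\end{equation}
The coefficients $c_i(\bar u):=\jp{\bar u}\psi_i(\hat u)$ satisfy $\sum_ic_i^2=\jp{\bar u}^2$. They are globally Lipschitz, because the derivative of $\bar u\mapsto\hat u$ has norm at most $\jp{\bar u}^{-1}$. None of these objects depends on $N$.

Let $C_M$ be such that $\|\bar u\|_{L^\infty}\leq C_M\|\bar u\|$. Using Lemma \ref{lem-block}, we choose $w_1,w_2,\dots$ one after another, with pairwise disjoint Fourier supports, such that $P_Nw_i=0$, $\|w_i\|^2\leq12\|F_i\|_Y$, and
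\begin{equation}\label{wi}
\sum_i\Big(\|B(w_i)-F_i\|_Y+\|\Delta w_i\|_Y+2C_M\|w_i\|_{L^1}\Big)+2\sum_{j<i}\|w_i\|_{L^1}\|w_j\|_{L^\infty}\leq\eta .
\end{equation}
Define
\[
w(u):=\sum_ic_i(\bar u)\,w_i .
\]
Then \eqref{w-lip} holds with $L':=\sum_i\operatorname{Lip}(c_i)(12\|F_i\|_Y)^{1/2}$. By orthogonality and \eqref{Fi},
\[
\|w(u)\|^2\leq24\jp{\bar u}^2\|D(\hat u)\|_Y=24\,r_X(\bar u).
\]
With (D3) this gives \eqref{w-size}. The first bound in \eqref{w-stress} follows from \eqref{wi} and $c_i\leq\jp{\bar u}$. Finally,
\begin{align*}
X(\bar u)-\Delta w-B(\bar u+w)={}&\sum_ic_i^2\big(D(\hat u)-F_i\big)+\sum_ic_i^2\big(F_i-B(w_i)\big)-\sum_ic_i\Delta w_i\\
&+\P\div\Big(\bar u\otimes w+w\otimes\bar u+\sum_{i\neq j}c_ic_j\,w_i\otimes w_j\Big).
\end{align*}
By \eqref{Fi}, the first sum has norm at most $3\eta\jp{\bar u}^2$ in $Y$. By \eqref{wi}, the other terms together have norm at most $\eta\jp{\bar u}^2$.
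\end{proof}

\section{Reynolds stress and feedback}\label{sec-stress}

In this section we prove Proposition \ref{prop-main}. Its conclusions become stronger when $\delta$ decreases, so we may assume that $\delta$ is small in terms of the constant $L$ of the drift $X$.

We choose three parameters in this order: $\eta$ small, then $M$ large, then $N\geq M$ large. We always assume
\begin{equation}\label{M-cond}
M\geq1/\tau,\qquad AM^{-3/4}\leq\eta .
\end{equation}
Throughout this section, $C$ denotes constants that depend only on $X$, $\delta$, $\tau$ and $A$. In particular, $C$ is independent of $\eta$, $M$, $N$ and of the data $(W,v_0)$.

\subsection{The new drift}

Let $w$ be given by Lemma \ref{lem-w}. For $u\in H$ set
\[
y(u):=u-w(u),\qquad h(u):=Q_My(u),
\]
so that $y=\bar u+h$ and $u=\bar u+w+h$. The switch and the switched term are
\[
\chi(u):=\kappa\big(\|h(u)\|/\eta\big)\big(1-\kappa(\delta\|u\|)\big),\qquad
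\mathcal S(u):=\chi(u)\big(B(P_{1/\delta}u)-X(y(u))\big).
\]
The new drift is
\begin{equation}\label{def-newX}
\wt X(u):=X(y(u))-\Delta w(u)+\mathcal S(u).
\end{equation}
Since $\chi(u)=0$ for $\|u\|\geq2/\delta$, estimate \eqref{w-size} gives
\begin{equation}\label{S-bound}
\|\mathcal S(u)\|_{H^{-1}}\leq C\quad\text{for all }u,\qquad\text{and}\qquad\mathcal S(u)=0\quad\text{if }\|h(u)\|\leq\eta .
\end{equation}

The maps $w$, $y$ and $\chi$ are Lipschitz, $w$ has finite-dimensional smooth range, and $\chi$ has bounded support. Hence $\wt X$ satisfies (D1).

If $u\in K$, then $\bar u\in K$, so $r(\bar u)=0$ and $w(u)=0$ by \eqref{w-size}. Moreover $\|h(u)\|\leq AM^{-3/4}\leq\eta$, so $\mathcal S(u)=0$. Thus $\wt X(u)=X(u)=B(u)$, which is (D2).

\subsection{Estimates of the Reynolds stress}

We compare $X(y)$ with $X(\bar u)$ by (D1), and $B(u)$ with $B(\bar u+w)$ by \eqref{B-lip}. Together with \eqref{w-size} and \eqref{w-stress}, this gives
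\begin{equation}\label{settled}
\|X(y)-\Delta w-B(u)\|_Y\leq4\eta\jp u^2+C\jp u\,\|h\|\qquad\text{for all }u\in H .
\end{equation}
By \eqref{def-newX},
\begin{equation}\label{convex}
\wt X(u)-B(u)=(1-\chi)\big(X(y)-\Delta w-B(u)\big)+\chi\big(B(P_{1/\delta}u)-B(u)-\Delta w\big).
\end{equation}

Suppose that $\|u\|\leq1/\delta$. If $\chi<1$, then $\|h\|<2\eta$, and by \eqref{settled} the first bracket in \eqref{convex} has norm at most $C\eta$. The second bracket has norm at most $2\|u\|\|Q_{1/\delta}u\|+C\eta$. For small $\eta$ this proves \eqref{it-static}. It also gives $\wt r(u)\leq1+2\|u\|^2$ for these $u$.

If $\|u\|>1/\delta$, then \eqref{convex}, (D1), \eqref{w-size} and \eqref{w-stress} give
\[
\wt r(u)\leq2\|u\|^2+(20L+1)\jp u\leq3\|u\|^2,
\]
because $\delta$ is small in terms of $L$. Thus (D3) holds, and $\wt X$ is a drift.

\subsection{Comparison of the trajectories}

Let $U$ and $\wt U$ be as in Proposition \ref{prop-main}, and let $\xi=e^{t\Delta}v_0+\cI W$. We abbreviate
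\[
w(t):=w(\wt U(t)),\qquad y(t):=y(\wt U(t)),\qquad h(t):=h(\wt U(t)),\qquad\mathcal S(t):=\mathcal S(\wt U(t)).
\]
By \eqref{w-size}, $\|w(0)\|\leq9m$.

\medskip
\noindent{\bf $\bullet$ The equation for $y$.} Let $\|y\|_\infty:=\sup_{[0,T]}\|y\|$, which is finite. Since $P_M\Delta w=0$, the low modes $P_M\wt U=P_My$ satisfy
\[
\mathrm{d}(P_My)=\big(\Delta P_My+P_MX(y)+P_M\mathcal S\big)\d t+P_M\mathrm{d}W .
\]
This bounds $[P_M\wt U]_T$. By \eqref{w-lip}, we get
\[
[w]_T\leq C'(m+\|y\|_\infty),
\]
where $C'$ may depend on $\eta$ and $M$, but not on $N$ or on the data. Subtracting \eqref{parts}, with $g=w$, from the mild equation for $\wt U$, we obtain
\begin{equation}\label{y-eq}
y=\xi'+\cJ X(y),\qquad\xi':=\xi-e^{t\Delta}w(0)-\cI w+\cJ\mathcal S .
\end{equation}
By \eqref{I-est},
\[
\|\cI w(t)\|_{H^{3/4}}\leq CC'N^{-1/36}(m+\|y\|_\infty).
\]
Then \eqref{apriori} and \eqref{S-bound} yield
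\[
\|y\|_\infty\leq Cm+CC'N^{-1/36}(m+\|y\|_\infty).
\]
Given $\eta$ and $M$, we choose $N$ so large that the last term can be absorbed and
\begin{equation}\label{y-bound}
\|y(t)\|+\|\wt U(t)\|\leq Cm,\qquad\|\cI w(t)\|_{H^{3/4}}\leq M^{-1}m\qquad\text{for }t\leq T .
\end{equation}
This choice of $N$ is independent of the data.

\medskip
\noindent{\bf $\bullet$ The switch turns off.} By \eqref{y-eq} and \eqref{y-bound}, the difference $y(t)-e^{t\Delta}(v_0-w(0))$ is bounded by $Cm$ in $H^{3/4}$. Hence $\|h(t)\|\leq C(e^{-M^2t}+M^{-3/4})m$. The same bound holds for $Q_MU$ by \eqref{U-est}. Therefore
\begin{equation}\label{tail}
\|h(t)\|+\|Q_MU(t)\|\leq CM^{-3/4}m\qquad\text{for }t\in[1/M,T].
\end{equation}
Take $M$ so large that $CM^{-1/4}\leq\eta$, with $C$ as in \eqref{tail}. There are two cases.

If $m\leq M^{1/2}$, then $\mathcal S(t)=0$ on $[1/M,T]$ by \eqref{S-bound}. By \eqref{J-est}, $\|\cJ\mathcal S(t)\|\leq CM^{-1/2}$ on $[0,T]$. If $m>M^{1/2}$, we use only that $\mathcal S$ is bounded in $H^{-1}$. In both cases,
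\begin{equation}\label{S-small}
\|\cJ\mathcal S(t)\|\leq CM^{-1/2}m\quad\text{on }[0,T],\qquad\|\mathcal S(t)\|_Y\leq CM^{-1}m^2\quad\text{on }[1/M,T].
\end{equation}

\medskip
\noindent{\bf $\bullet$ The variable $y$ follows the old trajectory.} By \eqref{y-bound} and \eqref{S-small},
\[
\|\xi'(s)-\xi(s)\|\leq C(e^{-M^2s}+M^{-1/2})m .
\]
Rescaling time shows that $\int_0^t(t-s)^{-7/8}e^{-M^2s}\d s\leq CM^{-1/4}$. Thus \eqref{stability} and \eqref{S-small} show that
\[
\zeta_1:=\cJ\big(X(y)-X(U)+\mathcal S\big)
\]
satisfies $\|\zeta_1(t)\|\leq CM^{-1/4}m$. We also have $\|\zeta_1(t)\|_{H^{7/9}}\leq Cm$, by (D1), \eqref{U-est}, \eqref{S-bound} and \eqref{y-bound}. Interpolation gives $\|\zeta_1(t)\|_{H^{3/4}}\leq CM^{-1/112}m$. Setting $\zeta:=\zeta_1-\cI w$, we arrive at
\begin{equation}\label{key}
\wt U(t)-U(t)=w(t)-e^{t\Delta}w(0)+\zeta(t),\qquad\sup_{t\leq T}\|\zeta(t)\|_{H^{3/4}}\leq CM^{-1/112}m .
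\end{equation}
For $t\geq\tau$ we have $\|e^{t\Delta}w(0)\|_{H^{3/4}}\leq Ce^{-M^2\tau/2}m$. Hence
\begin{equation}\label{key-late}
\|y(t)-U(t)\|_{H^{3/4}}\leq CM^{-1/112}m\qquad\text{for }t\in[\tau,T].
\end{equation}

\subsection{Verification of the iterative estimates}

By (D1) and \eqref{B-lip},
\begin{equation}\label{r-lip}
|r(u)-r(u')|\leq(L+\|u\|+\|u'\|)\|u-u'\| .
\end{equation}
Applying $P_M$ to \eqref{key} gives $P_M\wt U-P_MU=P_M\zeta$. Hence \eqref{w-size} and \eqref{r-lip} give
\begin{equation}\label{w-along}
\|w(t)\|\leq5\,r(P_MU(t))^{1/2}+CM^{-1/224}m\qquad\text{for }t\in[0,T].
\end{equation}
Since $\|w(0)\|\leq5r(P_Mv_0)^{1/2}$, estimate \eqref{it-early} follows from \eqref{key} for large $M$. Estimate \eqref{it-weak} also follows from \eqref{key}, because
\[
\|w(t)\|_{H^{-1}}\leq M^{-1}\|w(t)\|\leq CM^{-1}m.
\]

Now let $t\in[\tau,T]$, so that $t\geq1/M$ by \eqref{M-cond}. By \eqref{tail} and \eqref{r-lip},
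\[
r(P_MU(t))\leq r(U(t))+CM^{-3/4}m^2.
\]
Since $\wt U=y+w$, estimates \eqref{key-late} and \eqref{w-along} give \eqref{it-late} for large $M$.

Next, \eqref{def-newX}, \eqref{settled}, \eqref{y-bound}, \eqref{tail} and \eqref{S-small} give
\[
\wt r(\wt U(t))\leq C\big(\eta+M^{-3/4}\big)m^2 .
\]
This proves \eqref{it-stress}, provided $\eta$ was chosen small and $M$ is large.

Finally, for large $M$ the right-hand side of \eqref{key-late} is at most $\delta m$. If $\|U(t)\|_{H^{3/4}}+\delta m\leq A$, then $y(t)\in K$, and so $P_M\wt U(t)=P_My(t)\in K$. By (D2) and \eqref{w-size}, $w(t)=0$. Hence $\wt U(t)=y(t)$, and \eqref{it-reg} follows. This completes the proof of Proposition \ref{prop-main}. \hfill$\square$

\section{Proof of main results}\label{sec-proofs}

\subsection{Main iteration}

Let $X_0$ be any drift that is bounded in $H^{-1}$, for instance $X_{\rm tr}$, and let $0<\ve\leq A^{-2}$. Set
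\[
\delta_q:=(2^{-q}\ve/12)^2\quad(q\geq1),\qquad\tau_0:=1.
\]
We construct drifts $X_q$ inductively. We write $r_q$ for their defects and $u_q$ for the corresponding solutions of \eqref{relaxed}.

Given $X_{q-1}$, use \eqref{U-est} to choose $0<\tau_q\leq\min\{A^{-2},\tau_{q-1}/2\}$ such that, for all data,
\begin{equation}\label{tau-choice}
\|u_{q-1}(t)-\xi(t)\|\leq2^{-q}m\qquad\text{for }t\leq\tau_q .
\end{equation}
Let $X_q$ be the drift given by Proposition \ref{prop-main} applied to $(X_{q-1},\delta_q,\tau_q)$.

For $q\geq1$ and $t\in[\tau_q,T]$, estimates \eqref{it-stress} and \eqref{it-late} give
\begin{equation}\label{cauchy}
r_q(u_q(t))\leq\delta_qm^2,\qquad\|u_{q+1}(t)-u_q(t)\|\leq6\delta_q^{1/2}m=2^{-q-1}\ve m .
\end{equation}
Hence $v(t):=\lim_qu_q(t)$ exists for every $t\in[0,T]$, with $v(0)=v_0$, and
\begin{equation}\label{conv}
\|v(t)-u_q(t)\|\leq2^{-q}\ve m\qquad\text{for }t\in[\tau_q,T],\ q\geq1 .
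\end{equation}

Since $\sum_q\delta_q\leq\ve/2$, estimates \eqref{it-weak} and \eqref{it-late} also give
\begin{align}
\|v(t)-u_0(t)\|_{H^{-1}}&\leq\ve m&&\text{for }t\in[0,T],\label{lim-weak}\\
\|v(t)-u_0(t)\|&\leq5\,r_0(u_0(t))^{1/2}+\ve m&&\text{for }t\in[\tau_1,T].\label{lim-late}
\end{align}
Induction on $q$ in \eqref{it-reg}, and lower semicontinuity of the norm, show that for $t\in[\tau_1,T]$,
\begin{equation}\label{lim-reg}
\|u_0(t)\|_{H^{3/4}}+\ve m\leq A\quad\Longrightarrow\quad\|v(t)-u_0(t)\|_{H^{3/4}}\leq\ve m .
\end{equation}

It remains to bound $v$ near $t=0$. Let $t\in(\tau_{q+1},\tau_q]$ with $q\geq1$. Then $u_{q-1}(t)$ is controlled by \eqref{tau-choice}. Two applications of \eqref{it-early} and (D3) control $u_q(t)$ and $u_{q+1}(t)$, and \eqref{conv} compares $u_{q+1}(t)$ with $v(t)$. We obtain, with an absolute constant $C_0$,
\begin{equation}\label{lim-early}
\|v(t)\|\leq C_0(\|\xi(t)\|+m)\qquad\text{for }t\in[0,\tau_1].
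\end{equation}

\subsection{The continuous solution operator}

\begin{proof}[Proof of Theorem \ref{thm-cocycle}]
For $t\leq T$ define $\varphi(t,W,v_0):=v(t)$. Let $\varphi_q(t,W,v_0):=u_q(t)$ for all $t\geq0$.

\medskip
\noindent{\bf $\bullet$ Continuity at positive times.} By \eqref{I-est} and Lemma \ref{lem-wp}, each $\varphi_q$ is continuous. By \eqref{conv}, $\varphi_q\to\varphi$ uniformly on $[\tau,T]\times\{m\leq R\}$ for all $\tau,R>0$. Thus $\varphi$ is continuous on $(0,T]\times\cW\times H$.

\medskip
\noindent{\bf $\bullet$ Continuity at the initial time.} We first record a consequence of \eqref{it-static}. Suppose that $a_n$ converges in $H$, that $j_n\to\infty$, and that $M_n$ is arbitrary. Then, for large $n$,
\begin{equation}\label{cont-conv}
r_{j_n}(P_{M_n}a_n)\leq\delta_{j_n}+2\|a_n\|\,\|Q_{1/\delta_{j_n}}a_n\|\to0 .
\end{equation}

Let $(t_n,W^n,v_0^n)\to(0,W,v_0)$ with $t_n>0$, and mark the corresponding objects with a superscript $n$. The numbers $m^n$ are bounded. Define $q=q_n$ by $t_n\in(\tau_{q+1},\tau_q]$, so that $q_n\to\infty$.

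Since $\xi^n\to\xi$ in $C([0,T];H)$, we have $\xi^n(t_n)\to v_0$. By \eqref{tau-choice}, $u^n_{q-1}(t_n)\to v_0$. We now apply \eqref{it-early} to the step from $q-1$ to $q$. By \eqref{cont-conv}, used with $a_n=u^n_{q-1}(t_n)$ and with $a_n=v_0^n$, its right-hand side tends to zero. Hence $u^n_q(t_n)\to v_0$. The same argument for the step from $q$ to $q+1$ gives $u^n_{q+1}(t_n)\to v_0$. Since $t_n>\tau_{q+1}$, estimate \eqref{conv} gives $v^n(t_n)\to v_0$.

Thus $\varphi$ is continuous on $[0,T]\times\cW\times H$.

\medskip
\noindent{\bf $\bullet$ The equation.} Let $0<s<t\leq T$. On $[s,t]$ we have $u_q\to v$ uniformly in $H$. By \eqref{cauchy} and \eqref{B-lip}, $X_q(u_q)\to B(v)$ uniformly in $Y$. Passing to the limit in the weak form of \eqref{relaxed} shows that $v$ satisfies \eqref{weak} between the times $s$ and $t$. Letting $s\to0$ and using the continuity of $v$, we obtain \eqref{weak} on $[0,T]$.

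\medskip
\noindent{\bf $\bullet$ Extension to all times.} Extend $\varphi$ inductively by
\[
\varphi(t+T,W,v_0):=\varphi(t,\theta_TW,\varphi(T,W,v_0)).
\]
The extension is continuous and its trajectories are weak solutions. We claim that, for every $t\geq0$,
\begin{equation}\label{diag}
a_q\to a\ \text{ in }H\quad\Longrightarrow\quad\varphi_q(t,W,a_q)\to\varphi(t,W,a).
\end{equation}
For $t\leq T$ this follows from \eqref{conv} and the continuity of $\varphi$. For larger $t$ it follows by induction, using the cocycle identity for $\varphi_q$. By \eqref{diag}, causality and the cocycle identity pass from $\varphi_q$ to $\varphi$. This proves (i) and (ii).

\medskip
\noindent{\bf $\bullet$ Bounds.} By \eqref{lim-late} and (D3),
\[
\|v(t)\|\leq11\|u_0(t)\|+5+\ve m\qquad\text{on }[\tau_1,T].
\]
Since $X_0$ is bounded in $H^{-1}$, we have $\|u_0(t)\|\leq e^{-t}\|v_0\|+C(1+[W]_T)$. Together with \eqref{lim-early}, this gives the first bound in (iv). The second follows because $11e^{-A}+A^{-2}\leq1/2$ for $A\geq A_0$.

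\medskip
\noindent{\bf $\bullet$ Compactness.} Let $0<t\leq T$ and $v_0^n\rightharpoonup v_0$. Then $\|e^{s\Delta}(v_0^n-v_0)\|$ is bounded and tends to zero for every $s>0$. By \eqref{stability} and dominated convergence, $\varphi_q(t,W,v_0^n)\to\varphi_q(t,W,v_0)$ for every $q$. By \eqref{conv}, the same holds for $\varphi$.

Similarly, by \eqref{U-est}, $\varphi_q(t,\cdot,\cdot)$ maps $\{m\leq R\}$ into a bounded subset of $H^{7/9}$. By \eqref{conv}, the image of this set under $\varphi(t,\cdot,\cdot)$ is totally bounded in $H$. Causality allows us to replace $W$ by the path stopped at time $t$, and hence $[W]_T$ by $[W]_t$. This proves (iii) for $t\leq T$. For $t>T$ it follows from (ii), (iv) and the continuity of $\varphi$.

\medskip
\noindent{\bf $\bullet$ Consistency.} By (D2), a weak solution with values in $K$ solves \eqref{relaxed} for every drift $X_q$. By uniqueness it equals $\varphi_q(\cdot,W,v_0)$ for all $q$, and hence $\varphi(\cdot,W,v_0)$ by \eqref{diag}. This proves (v).
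\end{proof}

\subsection{Markov solutions and attractors}

\begin{proof}[Proof of Corollary \ref{cor-stoch}]
By Kolmogorov's criterion, $W_f\in\cW$ almost surely and $[W_f]_T$ has finite moments of all orders. Each $\varphi_q(t,W,v_0)$ is a continuous function of $v_0$ and of $\cI W|_{[0,t]}\in C([0,t];H)$. The latter is measurable with respect to $\sigma(W(s):s\leq t)$. Hence the limit $\varphi(t,\cdot,\cdot)$ is measurable for the product of this $\sigma$-field with the Borel $\sigma$-field of $H$. In particular the solutions are adapted.

(i) The cocycle identity and the independence of the increments of $W$ give the Markov property. The Feller property follows from the continuity of $\varphi$ and dominated convergence. A Feller process with continuous paths is strong Markov.

Iterating Theorem \ref{thm-cocycle}(iv) shows that $v(t):=\varphi(t,W_f,0)$ satisfies $\sup_t\E\|v(t)\|<\infty$. Since $v(t+T)=\varphi(T,\theta_tW_f,v(t))$, Theorem \ref{thm-cocycle}(iii) shows that the laws of $v(t)$, $t\geq T$, are tight in $H$. The Krylov-Bogoliubov argument gives an invariant measure.

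(ii) We work on the shift invariant set of two-sided paths that are locally $2/5$-H\"older continuous, which has full Wiener measure. The cocycle identity holds for every such path. The variables $b_j:=1+[\theta_{-jT}W_f]_T$ are identically distributed and integrable. Hence $\sum_j2^{-j}b_j<\infty$ almost surely.

Start a solution from $v_0$ at a time in $(-(n+1)T,-nT]$, where $n\geq2$. By Theorem \ref{thm-cocycle}(iv) and causality, its norm at time $-T$ is at most
\[
C2^{-n}(\|v_0\|+b_{n+1})+C\sum_{j=2}^n2^{-j}b_j .
\]
For $v_0$ in a bounded set and $n$ large, this is at most
\[
\rho:=1+C\sum_{j\geq2}2^{-j}b_j.
\]
By Theorem \ref{thm-cocycle}(iii), the image of the closed ball of radius $\rho$ under $\varphi(T,\theta_{-T}W_f,\cdot)$ is compact. This random compact set absorbs all bounded sets at time zero, so Lemma \ref{lem-attr} applies.

(iii) Choose $v_*\in H$ at distance at least $3$ from $K$, and a smooth $e\in H$ with $\|e\|=1$. For $\lambda\in[0,1]$ let
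\[
X_0^\lambda(u):=X_{\rm tr}(u)+\lambda\big(1-\kappa(\|u-v_*\|)\big)e .
\]
Since $\|e\|_Y\leq1$, Lemma \ref{lem-X0} shows that $X_0^\lambda$ is a drift that is bounded in $H^{-1}$. Let $u_0^\lambda$ be its solution with data $(W_f,v_*)$. By the weak form of \eqref{relaxed} and dominated convergence,
\[
\E\big(u_0^\lambda(t)-v_*,e\big)=t(c+\lambda)+o(t)\qquad\text{as }t\to0,
\]
where $c$ does not depend on $\lambda$.

Given finitely many distinct values of $\lambda$, we can therefore find $t\in(0,T)$ at which these expectations are distinct. Run the construction from each $X_0^\lambda$, and call the resulting maps $\varphi^\lambda$. By \eqref{lim-weak}, for small $\ve$ the expectations $\E(\varphi^\lambda(t,W_f,v_*),e)$ are still distinct. So the number of different transition semigroups exceeds any finite bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-semiflow}]
The path $W(t)=tf$ is invariant under all shifts $\theta_s$. Set $S_tv_0:=\varphi(t,W,v_0)$. Properties (i), (ii), (iii) and (v) follow from Theorem \ref{thm-cocycle}.

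Iterating Theorem \ref{thm-cocycle}(iv) gives $\|S_tv_0\|\leq C(2^{-t/T}\|v_0\|+1)$, with $C$ depending on $A$ and $f$. Thus some closed ball absorbs all bounded sets. Its image under $S_T$ is compact and absorbing, and Lemma \ref{lem-attr} gives (iv). The last assertion is Corollary \ref{cor-stoch}(iii) with $G=0$.
\end{proof}

\subsection{Classical and Leray-Hopf solutions}

\begin{proof}[Proof of Theorem \ref{thm-leray}]
Take $X_0=X_{\rm tr}$, $\ve=A^{-2}$ and $W=0$, so that $m=1+\|v_0\|$. Since $X_0(u_0)$ is bounded in $H^{-1}$, we have $u_0\in L^2_{\rm loc}([0,\infty);H^1)$, and the energy identity for the heat equation applies. By \eqref{X0-est},
\begin{equation}\label{energy}
\|u_0(t)\|^2+2(1-A^{-1})\int_s^t\|u_0\|_{H^1}^2\d s'\leq\|u_0(s)\|^2\qquad\text{for }0\leq s\leq t .
\end{equation}
In particular $\|u_0(t)\|\leq e^{-t}\|v_0\|$ and $\int_s^\infty\|u_0\|_{H^1}^2\d s'\leq\|u_0(s)\|^2$.

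(i) Let $\|v_0\|\leq A$, so that $\ve m\leq2/A$. Call $t\in[\tau_1,T]$ \emph{good} if $\|u_0(t)\|_{H^{3/4}}\leq A/2$. By Chebyshev's inequality, the times in $[0,T]$ that are not good have measure at most $(1+4\|v_0\|^2)A^{-2}$.

At a good time $t$, estimate \eqref{lim-reg} gives $\|v(t)\|_{H^{3/4}}<A$. The local strong solution starting from $v(t)$ stays in $K$ for a short time, by Lemma \ref{lem-FK}. By the semigroup law and consistency, it coincides with $v$. Thus $v$ is smooth on an open interval with left endpoint $t$. It follows that all but countably many good times belong to the open set of times near which $v$ is smooth.

Next, $\int_{T/2}^T\|u_0\|_{H^1}^2\d t\leq e^{-T}A^2$. Hence there is $t_*\in[T/2,T]$ with $\|u_0(t_*)\|_{H^{3/4}}\leq Ae^{-A/2}$. By \eqref{lim-reg},
\[
\|v(t_*)\|_{H^{3/4}}\leq Ae^{-A/2}+2/A\leq c_0
\]
for $A\geq A_0$, where $c_0$ is the constant of Lemma \ref{lem-FK}. That lemma and consistency show that $v$ is smooth on $(t_*,\infty)$ and decays exponentially. This proves (i).

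(ii) For arbitrary $v_0$, estimates \eqref{lim-late} and \eqref{X0-est} give
\[
\|v(T)\|\leq9e^{-T}\|v_0\|+\ve m\leq\tfrac12\|v_0\|+1.
\]
Every bounded set thus enters the ball of radius $A$ in finite time, and the argument for (i) applies.

(iii) Fix $v_0$. The set of times at which $u_0(t)\notin K$ has measure at most $A^{-2}\|v_0\|^2$. Outside this set $r_0(u_0)=0$, and on it $r_0(u_0)\leq2\|v_0\|^2$. Using \eqref{lim-early} on $[0,\tau_1]$ and \eqref{lim-late} on $[\tau_1,A]$, we obtain
\begin{equation}\label{close}
\int_0^A\|v-u_0\|^2\d t+\int_0^A\|X_0(u_0)-B(u_0)\|_Y\d t\leq CA^{-2}m^4,
\end{equation}
with an absolute constant $C$.

By \eqref{energy} and \eqref{embed}, $u_0$ is bounded in $L^\infty_tH\cap L^2_tH^1$ and $\partial_tu_0$ is bounded in $L^\infty_tH^{-3}$, uniformly in $A$. By the Aubin-Lions lemma, along a subsequence of $A_n$, the functions $u_0$ converge in $L^2_{\rm loc}([0,\infty);H)$, strongly in $H$ at almost every time, and weakly in $H$ at every time. By \eqref{close}, the limit solves the NSE with datum $v_0$. By \eqref{energy}, it satisfies the energy inequality from $s=0$ and from almost every $s>0$. It is thus a Leray-Hopf solution. By \eqref{close}, $v$ has the same limit.
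\end{proof}

\section{Appendix}

We state the standard results used above.

\begin{lemma}[{Singular Gronwall inequality, \cite[Lemma 7.1.1]{Henry}}]\label{lem-gronwall}
Let $g,d\geq0$ be continuous on $[0,T]$, and suppose that $g(t)\leq d(t)+b\int_0^t(t-s)^{-7/8}g(s)\d s$ for all $t$. Then
\[
g(t)\leq d(t)+C\int_0^t(t-s)^{-7/8}d(s)\d s,
\]
where $C$ depends only on $b$ and $T$.
\end{lemma}

\begin{lemma}[Strong solutions, \cite{FK64,RRS16}]\label{lem-FK}
Let $f=0$ and $v_0\in H^{3/4}$. For some $t_1>0$, system \eqref{NSE} has a solution in $C([0,t_1];H^{3/4})$ that is smooth for $t>0$. There is an absolute constant $c_0\in(0,1)$ such that, if $\|v_0\|_{H^{3/4}}\leq c_0$, this solution is global and $\|v(t)\|_{H^{3/4}}\leq e^{-t}\|v_0\|_{H^{3/4}}$.
\end{lemma}

The decay in Lemma \ref{lem-FK} follows from the usual estimate
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|_{H^{3/4}}^2+\|v\|_{H^{7/4}}^2\leq C\|v\|_{H^{3/4}}\|v\|_{H^{7/4}}^2 .
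\]

\begin{lemma}[{Attractors, \cite[Theorem I.1.1]{Temam} and \cite[Theorem 3.11]{CF94}}]\label{lem-attr}
A continuous semiflow on $H$ with a compact set that absorbs all bounded sets has a compact global attractor.

Suppose that a continuous random dynamical system on $H$ has a random compact set that almost surely absorbs all bounded sets in the pullback sense. Then it has a random attractor, that is, a strictly invariant random compact set that almost surely attracts all bounded sets in the pullback sense.
\end{lemma}

\end{document}
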